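\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{intu}{Intuition}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\ZR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ZT}{\mathbb T}
\newcommand{\ZV}{\mathbb V}
\newcommand{\HH}{\mathsf H}
\newcommand{\bg}{\bar\gamma}
\newcommand{\bl}{\bar\lambda}
\newcommand{\hf}{\tfrac12}
\newcommand{\eit}{e^{it\Delta}}
\DeclareMathOperator*{\einf}{ess\,inf}
\DeclareMathOperator*{\esup}{ess\,sup}

\begin{document}

\title[Sharp fractal $L^2$ restriction estimate]{Sharp fractal $L^2$ restriction estimate for sets that are sparse at scale $R^{1/2}$}
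\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fractal $L^2$ restriction estimate of Du and Zhang controls a Schr\"odinger solution on an $\al$-dimensional union of unit cubes in $B^{n+1}(0,R)$ in terms of the number $\la=R^\beta$ of unit cubes per $R^{1/2}$-cube. For $n\geq3$ and $n\leq\al<n+1$ we improve it by a power of $R$ for every $\beta$ strictly between $\al-\frac{n+1}2$ and $\frac\al2$, the two values at which it is sharp. For $n\geq6$ we obtain the optimal bound in this whole range, namely $\la^{\frac1{n+1}}+R^{\frac{2\al-n}{2(n+2)}}$ up to $R^\e$. The proof combines refined decoupling, entropy along chains of wave packets, and the Furstenberg set estimate of Ren and Wang.
\end{abstract}

\maketitle

\section{Introduction}

We write
$$
\eit f(x)=(2\pi)^{-n}\int e^{i(x\cdot\xi+t|\xi|^2)}\widehat f(\xi)\,d\xi
$$
for the free Schr\"odinger evolution on $\ZR^n$. Carleson \cite{C} asked for which $s$ it converges almost everywhere to $f\in H^s$ as $t\to0$. For $n\geq2$ the threshold is $\frac n{2(n+1)}$. Necessity is due to Bourgain \cite{B}, and sufficiency to Du--Guth--Li \cite{DGL} for $n=2$ and Du--Zhang \cite{DZ} for $n\geq3$. The endpoint was recently obtained by OpenAI \cite{OAI}.

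The main theorem of \cite{DZ} is an estimate on fractal sets. Let $\gamma,\la\geq1$. We call a union $X$ of lattice unit cubes in $B^{n+1}(0,R)$ an \emph{$(\al,\gamma,\la)$-set} if every ball of radius $r\geq1$ contains at most $\gamma r^\al$ of the cubes, and every lattice $R^{1/2}$-cube meets at most $\la$ of them. For such $X$ and ${\rm supp}\,\widehat f\subset B^n(0,1)$, \cite[Theorem 1.6]{DZ} gives
\begin{equation}\label{eq-DZ}
\|\eit f\|_{L^2(X)}\leq C_\e\,\gamma^{\frac2{(n+1)(n+2)}}\la^{\frac n{(n+1)(n+2)}}R^{\frac\al{(n+1)(n+2)}+\e}\|f\|_2 .
\end{equation}
(There each occupied $R^{1/2}$-cube contains $\sim\la$ unit cubes. The two formulations are equivalent by pigeonholing.)

Suppose that $n\leq\al\leq n+1$ and $\gamma\sim1$. The case $\al=n$ is the one that governs Carleson's problem. Then \eqref{eq-DZ} is sharp at the largest value $\la=R^{\al/2}$ (see Du \cite{Du}), and also at $\la=R^{\al-(n+1)/2}$. Below the second value, the refined Strichartz estimate \cite{DGL,DGLZ} and H\"older's inequality give the better bound $(\la^2R)^{\frac1{2(n+2)}}$. Our main result settles the range in between.

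\begin{theorem}\label{thm-main}
Let $n\geq6$ and $n\leq\al\leq n+1$. For every $\e>0$ there is $C_\e$ such that
\begin{equation}\label{eq-main}
\|\eit f\|_{L^2(X)}\leq C_\e R^\e\Big(\la^{\frac1{n+1}}+\min\big\{\la^2R,\ \gamma^4R^{2\al-n}\big\}^{\frac1{2(n+2)}}\Big)\|f\|_2
\end{equation}
whenever $R\geq1$, $X$ is an $(\al,\gamma,\la)$-set and ${\rm supp}\,\widehat f\subset B^n(0,1)$.
\end{theorem}

This implies \eqref{eq-DZ}. Indeed, the bound in \eqref{eq-DZ} is the geometric mean, with weights $\frac n{n+1}$ and $\frac1{n+1}$, of the two bounds in the minimum. It also dominates $\la^{\frac1{n+1}}$, because we may assume $\la\lesssim\gamma R^{\al/2}$. For $\gamma\sim1$ and $\la=R^\beta$, the gain is a power of $R$ whenever $\al-\frac{n+1}2<\beta<\frac\al2$. No further gain is possible:

\begin{theorem}\label{thm-sharp}
Let $n\geq2$, $n\leq\al\leq n+1$ and $R^{n/4}\leq\la\leq R^{\al/2}$, with $R$ large. There are an $(\al,O(1),O(\la))$-set $X$ and a function $f\neq0$ with ${\rm supp}\,\widehat f\subset B^n(0,1)$ such that
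$$
\|\eit f\|_{L^2(X)}\gtrsim\Big(\la^{\frac1{n+1}}+\min\big\{\la^2R,\ R^{2\al-n}\big\}^{\frac1{2(n+2)}}\Big)\|f\|_2 .
$$
\end{theorem}

Since $\frac n4\leq\al-\frac{n+1}2$, this covers the whole intermediate range. In dimensions $3$, $4$ and $5$ we fall short of \eqref{eq-main}, but we still improve \eqref{eq-DZ} throughout that range.

\begin{theorem}\label{thm-low}
Let $n\geq3$, $n\leq\al<n+1$ and $\al-\frac{n+1}2<\beta<\frac\al2$. There is $\e_0=\e_0(n,\al,\beta)>0$ such that
$$
\|\eit f\|_{L^2(X)}\leq C_\gamma R^{\frac{n\beta+\al}{(n+1)(n+2)}-\e_0}\|f\|_2
$$
whenever $R\geq1$, $X$ is an $(\al,\gamma,R^\beta)$-set and ${\rm supp}\,\widehat f\subset B^n(0,1)$.
\end{theorem}

\begin{remark}
Other refinements of \eqref{eq-DZ} go in different directions. Kim \cite{K} replaced $\gamma^2$ by a product of two densities adapted to different scales. Du--Li--Wang--Zhang \cite{DLWZ} studied $L^p$ estimates for sets that are constrained only up to scale $R^{1/2}$. For $n=2$, Zhao--Zhao \cite{ZZ} found the optimal power of $R$ when $1<\al<2$ and $\la$ is unrestricted. We know of no earlier improvement of the exponents in \eqref{eq-DZ} in the intermediate range above.
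\end{remark}

Our framework is borrowed from Zhao--Zhao \cite{ZZ}. We take from that paper the counting of directions and times along paths of wave packets, the two-parameter family of tubes, the comparison of tubes of equal width, and the use of the Ren--Wang theorem \cite{RW} on short blocks of scales. Entropy along paths and projection theorems were applied to this circle of problems earlier in \cite{OAI}.

We add two things. The first is a projection estimate in all dimensions (Proposition \ref{prop-proj}). It shows that the solution obeys the decoupling exponent of one dimension lower, except at scales where its directions have dimension greater than $n-1$. The second is Lemma \ref{lem-key}, which limits what can happen before such an exceptional scale. It rules out the scenario allowed by \eqref{eq-DZ}, in which an extremal narrow stage is followed by an extremal broad stage.

Section \ref{sec-app} contains an application and the examples. In Section \ref{sec-main} we state the main proposition and deduce Theorems \ref{thm-main} and \ref{thm-low} from it. Sections \ref{sec-proj} and \ref{sec-pf} prove the proposition.

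\vspace{.1in}
\noindent\textbf{Notation.} Constants in $\lesssim$ and $\sim$ are independent of $R$. We write $A\lessapprox B$ for $A\leq R^{o(1)}B$ as $R\to\infty$, and $A\approx B$ when this holds both ways. Also $y_+=\max\{y,0\}$.

\section{Application and sharpness of Theorem \ref{thm-main}}\label{sec-app}

\subsection{Weighted estimate and the Schr\"odinger maximal function}

\begin{corollary}
Let $n\geq6$, $n\leq\al\leq n+1$ and $\la\geq1$. Let $\mu$ be a measure on $B^{n+1}(0,R)$ with $\mu(B(z,r))\lesssim r^\al$ for $r\geq1$ and $\mu(B(z,R^{1/2}))\leq\la$, for all $z$. If ${\rm supp}\,\widehat f\subset B^n(0,1)$, then
$$
\|\eit f\|_{L^2(d\mu)}\lessapprox\big(\la^{\frac1{n+1}}+R^{\frac{2\al-n}{2(n+2)}}\big)\|f\|_2 .
$$
\end{corollary}

\begin{proof}
The function $|\eit f|^2$ is dominated by its convolution with a rapidly decaying function, and translates of solutions are solutions. So it suffices to bound $\sum_B\mu(B)\int_B|\eit f|^2$ over lattice unit cubes $B$. Cubes with $\mu(B)<R^{-n-1}$ contribute $O(\|f\|_2^2)$. For dyadic $w\lesssim1$, the cubes with $\mu(B)\sim w$ form an $(\al,C/w,C\la/w)$-set. We apply Theorem \ref{thm-main} to each such set and use $w^{1-\frac2{n+1}}+w^{1-\frac4{n+2}}\lesssim1$.
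\end{proof}

In particular, let $\mu$ be the lift of Lebesgue measure to the graph of a measurable function $t(x)\in[0,R]$ on $B^n(0,R)$. Then the bound $R^{\frac n{2(n+1)}}$ for the linearized maximal function improves to $\la^{\frac1{n+1}}+R^{\frac n{2(n+2)}}$.

\subsection{Proof of Theorem \ref{thm-sharp}}
We use the lattice examples of \cite{BBCRV,Du}. Let $k\in\{n-1,n\}$, let $1\leq N\lesssim R^{1/4}$ be an integer, and let $c_0$ be a small constant. Take $\widehat f$ to be the indicator function of
$$
\Sigma=\big(N^{-1}\ZZ^k\cap B^k(0,\hf)+[0,c_0/R]^k\big)\times[0,c_0R^{-1/2}]^{n-k}.
$$
Let $X$ consist of the unit cubes that meet the $c_0$-neighborhood of
$$
\big(2\pi N\ZZ^k\cap B^k(0,R/4)\big)\times[0,R^{1/2}]^{n-k}\times\big(2\pi N^2\ZZ\cap[0,R/4]\big).
$$
On this neighborhood the phase is within $O(c_0)$ of $2\pi\ZZ$. Hence
$$
\|\eit f\|_{L^2(X)}^2\gtrsim|\Sigma||X|\,\|f\|_2^2\sim RN^{-2}\|f\|_2^2 .
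$$
An $r$-ball contains $O(r^n)$ cubes of $X$ if $r\leq N^2$, and $O(r^{k+1}\min\{r,R^{1/2}\}^{n-k}N^{-k-2})$ cubes if $r\geq N^2$.

First take $k=n$ and $N^{n+2}\sim R^{\frac{n+1}2}/\la_0$, where $\la_0=\min\{\la,R^{\al-\frac{n+1}2}\}\geq R^{n/4}$. For $N^2\leq r\leq R$ the count is $\lesssim\la_0(rR^{-1/2})^{n+1}\leq r^\al$, and $RN^{-2}\sim(\la_0^2R)^{\frac1{n+2}}$. This gives the second term.

The second term is at least $R^{1/4}$, so the first matters only if $\la\geq R^{\frac{n+1}4}$. In that case take $k=n-1$ and $N^{n+1}\sim R^{\frac{n+1}2}/\la$. For $r\geq N^2$ the count is
$$
\lesssim\la\min\{(rR^{-1/2})^{n+1},(rR^{-1/2})^n\}\leq r^\al,
$$
and $RN^{-2}\sim\la^{\frac2{n+1}}$. \qed

\section{Main proposition and proofs of Theorems \ref{thm-main} and \ref{thm-low}}\label{sec-main}

Averaging over translations, we may identify each cube of $X$ with a corner and replace $\|\eit f\|^2_{L^2(X)}$ by a sum over the finite set $X\subset\ZZ^{n+1}$. We may also assume $\gamma,\la\lesssim R^{n+1}$. Consider a sequence of $(\al,\gamma,\la)$-sets and functions with $\|f\|_2=1$, along which $R\to\infty$ and
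\begin{equation}\label{eq-seq}
\log_R\gamma\to\bg,\qquad\log_R\la\to\bl,\qquad\log_R\sum_{(x,t)\in X}|\eit f(x)|^2\to\chi\geq0 .
\end{equation}
Put $a=n+1-\al\in[0,1]$. The next proposition turns the problem of bounding $\chi$ into a problem about functions of one variable.

\begin{proposition}\label{prop-main}
Let $n\geq2$. There are integrable functions $c\geq0$ and $g\leq n$ on $[0,\hf]$, and a nondecreasing function $k$ with $k(0)=0$, with the following properties. Write
$$
G(u)=\int_0^u(2c+g),\qquad e=(g-(n-1)c)_+,\qquad E(u)=\int_0^ue,
$$
and $B_j=\{g>(j-1)c\}$ for $2\leq j\leq n$.
\begin{enumerate}
\item[(P1)] $\chi\leq1-2\int_0^{1/2}c$.
\item[(P2)] $G(u)\geq au-\bg$ for all $u$, and $G(\hf)\geq\frac{n+1}2-\bl+k(\hf)$.
\item[(P3)] For almost every pair $v<w$ whose midpoint $y$ has $c(y)<1$, we have $g(v)+g(w)\leq n$. If moreover $v\in B_j$, then
$$n-g(w)\geq j(1-c(y))+\min\{c(y),g(v)\}.$$
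\item[(P4)] $c\geq1$ almost everywhere on $B_n=\{e>0\}$. In particular $g\leq nc$.
\item[(P5)] If $k<E$ on $(u,\hf)$, then $G(\hf)\geq a(1-u)-\bg+k(u)$.
\item[(P6)] If $|B_n|>0$ and $u=\einf B_n$, then $G(\hf)\geq a(1-u)-\bg-nk(\hf)$.
\end{enumerate}
\end{proposition}

\begin{intu}
The variable $u$ refers to frequency caps of size $R^{-u}$. When such caps are merged, $2c(u)$ is the rate at which mass is lost and $g(u)$ is the rate of constructive interference. In the two examples of Section \ref{sec-app} we have $c=1$, and $g=n$ or $n-1$, up to $u=\log_RN$. After that $c=g=0$. Property (P3) says that interference at levels $v$ and $w$ costs mass at the time scale $R^{v+w}$.
\end{intu}

Define
$$
\theta=2\int_0^{1/2}c,\qquad Z(u)=\int_0^u(g-(n-1)c),\qquad N(u)=\int_0^u(nc-g).
$$
Then $N$ is nondecreasing, $\chi\leq1-\theta$, and
\begin{equation}\label{eq-G}
G(\hf)=\tfrac{n+1}2\theta+Z(\hf)=\tfrac{n+2}2\theta-N(\hf).
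\end{equation}

\begin{lemma}\label{lem-key}
Suppose that $Z(\hf)>k(\hf)$, and let $u_0=\sup\{u:k(u)\geq E(u)\}$. Assume either that $n\geq6$, or that $n\geq3$ and $g\geq(n-1)c$ almost everywhere. Then
\begin{equation}\label{eq-key}
N(\hf)+E(u_0)\geq au_0-\bg .
\end{equation}
\end{lemma}

\begin{proof}[Proof of (Proposition \ref{prop-main} and Lemma \ref{lem-key} $\implies$ Theorem \ref{thm-main})]
By \eqref{eq-G} and (P2), $\chi\leq\frac{2\bl+1}{n+2}$. If $Z(\hf)\leq k(\hf)$, the same two facts give $\chi\leq\frac{2\bl}{n+1}$.

Suppose that $Z(\hf)>k(\hf)$. Since $k$ is nondecreasing and $E$ is continuous, $k(u_0)\geq E(u_0)$. Adding (P5) at $u_0$ to \eqref{eq-key} gives $\frac{n+2}2\theta\geq a-2\bg$, and therefore
\begin{equation}\label{eq-second}
\chi\leq\frac{2\al-n+4\bg}{n+2}.
\end{equation}
So no sequence \eqref{eq-seq} violates \eqref{eq-main} by a power of $R$.
\end{proof}

\begin{proof}[Proof of (Proposition \ref{prop-main} and Lemma \ref{lem-key} $\implies$ Theorem \ref{thm-low})]
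If the theorem fails, there is a sequence with $\bg=0$, $\bl=\beta$ and $\chi\geq\frac{2(n\beta+\al)}{(n+1)(n+2)}$. This number exceeds both $\frac{2\beta}{n+1}$ and $\frac{2\al-n}{n+2}$. As in the previous proof, it follows that $Z(\hf)>k(\hf)$.

Let $u_1=\einf B_n$ and $S=\int_0^{1/2}((n-1)c-g)_+$. We have $nc-g=c-e+((n-1)c-g)_+$ and $c\geq e$. So (P2) gives
$$
N(\hf)\geq\int_0^{u_1}c+S\geq\frac{G(u_1)}{n+1}+S\geq\frac{au_1}{n+1}+S .
$$
Adding (P6) to $n$ times the second inequality in (P2) gives
$$
(n+1)G(\hf)\geq n(\tfrac{n+1}2-\beta)+a(1-u_1).
$$
By \eqref{eq-G}, these two bounds yield
$$
\tfrac{(n+1)(n+2)}2(1-\theta)\leq n\beta+\al-(n+1)S .
$$
Hence $S=0$. Lemma \ref{lem-key} now applies and gives \eqref{eq-second}, a contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{lem-key}: preliminaries}
The running maximum of $Z$ is absolutely continuous. Its derivative is therefore positive on a set of positive measure on which it exceeds $k(\hf)$. Almost every point $u^*$ of this set is a density point of $B_n$ and satisfies
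\begin{equation}\label{eq-record}
Z(u^*)>k(\hf),\qquad Z(u^*)>Z(u)\quad\text{for all }u<u^* .
\end{equation}
Fix such a point. Since $E\geq Z$, we have $u_0<u^*$.

Every $y$ near $u^*$ is the midpoint of a set of pairs from $B_n$ of positive measure. By (P4), $g>n-1\geq n/2$ on $B_n$. So (P3) shows that $c\geq1$ almost everywhere near $u^*$. Put
$$
m=\esup\{u<u^*:c(u)<1\},\qquad h=u^*-m>0,
$$
with $m=0$ if the set is null. Thus $c\geq1$ on $(m,u^*)$.

Translation is continuous in $L^1$, so we may pass to limits in (P3). This gives
\begin{equation}\label{eq-reflect}
g(m-r)+g(m+r)\leq n\quad\text{for a.e. }0<r<\min\{m,h\}.
\end{equation}
Similarly, if every neighborhood of $v$ meets $B_j$ in positive measure and $v\leq w_1<w_2\leq\hf$, then
\begin{equation}\label{eq-double}
\int_{w_1}^{w_2}(n-g)\geq j(w_2-w_1)-2j\int_{(v+w_1)/2}^{(v+w_2)/2}c .
\end{equation}
Here we used that $n-g(w)\geq j(1-c(y))$ is trivial when $c(y)\geq1$.

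Finally, let $\nu=nc-g+e=\max\{nc-g,c\}$. The left side of \eqref{eq-key} is at least $\int_0^{u_0}\nu$. Also $e\leq1$ almost everywhere, and $\nu\geq1$ on $(m,u^*)$.

\subsection{The case $n\geq6$}
Let $v_j=\einf B_j$, so that $v_3\leq v_4<u^*$. Since $n\geq6$, almost everywhere we have
\begin{equation}\label{eq-slopes}
nc-g\geq G'\ \text{ on }(0,v_3),\qquad\nu\geq\tfrac35G'\ \text{ on }(0,v_4),\qquad\nu\geq\tfrac1{n+2}G' .
\end{equation}
If $m\leq v_3$, then $\int_0^{u_0}\nu\geq G(\min\{u_0,v_3\})+(u_0-v_3)_+\geq au_0-\bg$, and we are done. So assume that $L:=m-v_3>0$.

\smallskip
\emph{Step 1: $L\leq h$.} Suppose not, and let $v=\esup(B_3\cap(0,m-h))$. By \eqref{eq-record} with $u=m$, we have $\int_m^{u^*}(n-g)<h$. Apply \eqref{eq-double} with $j=3$ on $[m,u^*]$. Since $(v+u^*)/2\leq m$, we get $\int_v^mc>h/3$. Now $g\leq2c$ on $(v,m-h)$, and $\int_{m-h}^{u^*}g\leq nh$ by \eqref{eq-reflect}. Therefore
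$$
Z(u^*)-Z(v)\leq nh-(n-1)h-(n-3)\int_v^mc<0,
$$
which contradicts \eqref{eq-record}.

\smallskip
\emph{Step 2: the contribution near $m$.} Let $j\in\{3,4\}$ be such that $L_j:=m-v_j>0$, and put $C_j=\int_{m-L_j/2}^mc$. By Step 1, \eqref{eq-reflect} and \eqref{eq-double},
\begin{equation}\label{eq-two}
\int_{m-L_j/2}^{m+L_j/2}(nc-g)\geq nC_j,\qquad\int_m^{m+L_j}(nc-g)\geq jL_j-2jC_j .
\end{equation}
Since $\nu\geq c$, the integral of $\nu$ over $[m-L_j/2,m+L_j]$ is at least $nC_j+L_j/2$, and also at least $jL_j-(2j-1)C_j$. Eliminating $C_j$ gives
\begin{equation}\label{eq-kappa}
\int_{m-L_j/2}^{m+L_j}\nu\geq b_jL_j,\qquad b_j=\frac{nj+j-\frac12}{n+2j-1}.
\end{equation}
These constants increase with $n$. For $n=6$ we have $b_3=\frac{41}{22}$ and $b_4=\frac{55}{26}$. For $n=7$ we have $b_3=\frac{47}{24}$.

\smallskip
\emph{Step 3: the case $u_0\leq m$.} By \eqref{eq-slopes} and \eqref{eq-two},
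$$
N(\hf)\geq G(v_3)+\max\{6C_3,\,3L-6C_3\}\geq av_3-\bg+L\geq au_0-\bg .
$$

\emph{Step 4: the case $u_0>m$.} Put $\Gamma=\bg+(1-a)m$, so that $G(u)\geq u-\Gamma$ on $[0,m]$. Consequently $\int\varrho\,G'\geq\int\varrho-\Gamma$ for every nonincreasing $\varrho:[0,m]\to[0,1]$. We combine this with \eqref{eq-slopes} to show that
\begin{equation}\label{eq-W}
\int_0^{m+L}\nu\geq v_3+2L-\Gamma=m+L-\Gamma .
\end{equation}

Let $y=v_4-v_3$. If $y\leq L/5$, we use the interval $[0,v_4]$, the bound \eqref{eq-kappa} with $j=4$, and the interval $[m+L-y,m+L]$. The integral is then at least
$$
v_3+\tfrac35y-\Gamma+\tfrac{55}{26}(L-y)+y\geq v_3-\Gamma+\big(\tfrac{22}{13}+\tfrac8{25}\big)L .
$$
If $y>L/5$, we use $[0,v_3+L/2]$ and \eqref{eq-kappa} with $j=3$. The integral is then at least
$$
v_3-\Gamma+\big(\tfrac3{25}+\tfrac3{10(n+2)}+b_3\big)L .
$$
Both coefficients of $L$ exceed $2$ for all $n\geq6$, so \eqref{eq-W} holds. As $m+L\leq u^*$, it follows that $\int_0^{u^*}\nu\geq u^*-\Gamma$. Hence
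$$
N(\hf)+E(u_0)\geq\int_0^{u^*}\nu-\int_{u_0}^{u^*}e\geq u_0-\Gamma\geq au_0-\bg .
$$

\subsection{The case $n\geq3$ and $g\geq(n-1)c$}
We claim that $U=\{c>0\}\cap(0,m)$ is null. On $(m,u^*)$ we have $n-g\leq1$. So \eqref{eq-reflect} gives $c\leq\frac1{n-1}$ on $(m-h,m)\cap(0,m)$. Also $U\subset B_{n-1}$, and $g>0$ on $U$. By (P3), for almost all $v\in U$ and $w\in(m,u^*)$,
\begin{equation}\label{eq-forced}
c\big(\tfrac{v+w}2\big)>1-\tfrac1{n-1}\geq\tfrac1{n-1}.
\end{equation}
Taking $v>m-h$ and $w<2m-v$, we see that $U\cap(m-h,m)$ is null. If $U$ were not null, we could take $v$ near $\esup U\leq m-h$ and $w$ near $m$. Then \eqref{eq-forced} would give a subset of $U$ of positive measure to the right of $\esup U$. This proves the claim.

It follows that $G(m)=0$, so $am\leq\bg$. Thus $\int_0^{u_0}\nu\geq(u_0-m)_+\geq au_0-\bg$. This completes the proof of Lemma \ref{lem-key}. \qed

\section{A projection estimate}\label{sec-proj}

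\subsection{Dimensions of labels}\label{sec-labels}
A \emph{system} is a sequence of finite probability spaces with a parameter $\rho\to\infty$. A \emph{label} is a random variable on them with $\rho^{O(1)}$ values. We call a label $A$ \emph{flat of dimension $\HH(A)$} if it has at most $\rho^{\HH(A)+o(1)}$ values, each of probability at most $\rho^{-\HH(A)+o(1)}$. We say that $A$ \emph{determines} $B$ if each value of $A$ is compatible with $\rho^{o(1)}$ values of $B$. Two labels are \emph{equivalent} if each determines the other. We write $[y]_s$ for $y$ rounded to the lattice of spacing $\rho^{-s}$.

We pass to subsequences freely and use three standard facts.
\begin{enumerate}
\item Conditioning on an event of probability $\rho^{-o(1)}$ preserves flatness and dimension. By dyadic pigeonholing and diagonalization, such a conditioning makes any countable family of labels flat. The same holds for families of roundings with real parameters, by approximation with rational ones. Whenever we write a dimension, this has been done.
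\item The dimension is the limit of the Shannon entropy divided by $\log\rho$. So $\HH(A\mid B):=\HH(A,B)-\HH(B)$ obeys the chain rule and decreases under further conditioning.
\item We may \emph{fix} a label $C$. By Markov's inequality, for all values of $C$ outside a set of probability $o(1)$, the conditional law makes $A$ flat of dimension $\HH(A\mid C)$.
\end{enumerate}

Let $Z=(X,t)\in\ZR^n\times\ZR$ and $\vt\in\ZR^n$ be bounded labels with values in the lattice of spacing $\rho^{-1}$. Put $Y=[X-t\vt]_1$. Then $(\vt,Y)$ records the line of slope $\vt$ through $Z$. We say that $\vt$ is \emph{$j$-broad} if there is $\Delta=\rho^{-o(1)}$ such that
$$
\mathbb P\big({\rm dist}(\vt,\Pi(Z))\leq\Delta\big)\to0
$$
for every choice of $(j-1)$-dimensional affine planes $\Pi(Z)$ depending on $Z$.

\begin{proposition}\label{prop-proj}
Let $0<\sigma\leq1$ and $\beta\geq0$. Suppose that, for $0\leq s\leq1$,
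\begin{equation}\label{eq-hyp}
\HH(Z\mid\vt)=\HH(Z),\qquad\HH([\vt]_s)\geq\beta s,\qquad\HH([t]_s\mid\vt,Y)=\sigma s .
\end{equation}
Put $p=\HH(Z)-\sigma=\HH(Y\mid\vt)$. Then:
\begin{enumerate}
\item[(a)] $p\geq\beta$;
\item[(b)] if $\beta>n-\sigma$, then $p\geq n$;
\item[(c)] if $1\leq j\leq n$ and $\vt$ is $j$-broad, then $p\geq j\sigma+\min\{1-\sigma,\beta\}$.
\end{enumerate}
\end{proposition}

The first condition in \eqref{eq-hyp} says that $Z$ and $\vt$ have zero mutual information. We use it in the following form. If $\vt$ determines $\vt^\flat$, and $(Z,\vt^\flat)$ determines $A$, then
\begin{equation}\label{eq-ind}
\HH(A\mid\vt)=\HH(A\mid\vt^\flat).
\end{equation}

\subsection{The planar case}
A $(\delta,s,C)$-set is a $\delta$-separated set with at most a fraction $Cr^s$ of its elements in any ball of radius $r\geq\delta$. We state the Furstenberg set estimate with the roles of points and lines exchanged.

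\begin{theorem}[{\cite[Theorem 4.1]{RW}}]\label{thm-RW}
Let $0<\sigma\leq1$, $0<\tau\leq2$ and $\e>0$. There is $\eta>0$ such that the following holds for small $\delta$. Suppose that each member of a $(\delta,\tau,\delta^{-\eta})$-set of lines passes within $O(\delta)$ of every point of some $(\delta,\sigma,\delta^{-\eta})$-set of $\sim M$ points in the unit square. Then the union of these sets has $\delta$-covering number $\gtrsim M\delta^{-\min\{\tau,\frac{\sigma+\tau}2,1\}+\e}$.
\end{theorem}

\begin{lemma}\label{lem-planar}
Let $n=1$ and $0<\sigma,\beta\leq1$. Assume \eqref{eq-hyp}, with $\geq$ allowed in the last condition. Then $\HH(Y\mid\vt)\geq\min\{1,\sigma+\beta\}$. If the hypotheses hold up to an additive error $\e'$, then the conclusion holds up to an error that tends to $0$ with $\e'$.
\end{lemma}

\begin{proof}
Let $p_0$ be the infimum of $\HH(Y\mid\vt)$ over all systems that satisfy the hypotheses. Rounding such a system at scale $\rho^{-s}$ gives another one, with parameter $\rho^s$. So the line $\ell=(\vt,Y)$ satisfies $\HH([\ell]_s)\geq(\beta+p_0)s$.

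Fix a small $\eta>0$. Discard the pairs $(Z,\ell)$ of probability less than $\rho^{-\HH(Z,\ell)-\eta}$. Then discard the lines whose remaining probability is less than $\rho^{-\HH(\ell)-\eta}$. This removes probability $o(1)$. By flatness, the remaining lines form a $(\rho^{-1},\beta+p_0,\rho^{O(\eta)})$-set, and each carries a $(\rho^{-1},\sigma,\rho^{O(\eta)})$-set of $\rho^{\HH(Z\mid\ell)+O(\eta)}$ points.

We have $\HH(Z)-\HH(Z\mid\ell)=\HH(Y\mid\vt)$. So after pigeonholing the number of points on a line, Theorem \ref{thm-RW} yields
$$
p_0\geq\min\big\{\beta+p_0,\ \tfrac{\sigma+\beta+p_0}2,\ 1\big\}.
$$
As $\beta>0$, this means that $p_0\geq\min\{1,\sigma+\beta\}$. The last assertion follows by diagonalizing a sequence of counterexamples with $\e'\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-proj}}
For (a) and (b) we put $j=0$ and skip the first step.

\smallskip
\emph{Step 1: choice of coordinates.} Let $\vt^{(1)},\dots,\vt^{(j)}$ be copies of $\vt$ such that all $j+1$ slopes are conditionally independent given $Z$. By broadness, with probability $1-o(1)$,
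$$
|(\vt,1)\wedge(\vt^{(1)},1)\wedge\dots\wedge(\vt^{(j)},1)|\gtrsim\Delta^j .
$$
Restrict to this event, and to values of $Z$ of probability at least $\rho^{-\HH(Z)-o(1)}$. The tuple $(Z,\vt,\vt^{(1)},\dots,\vt^{(j)})$ then has dimension $\HH(Z)+(j+1)\HH(\vt)$. Hence we may fix the $j$ copies without affecting \eqref{eq-hyp} or $p$. By \eqref{eq-ind}, we then also have $\HH([t]_s\mid[X-t\vt^{(i)}]_1)=\sigma s$.

Apply a linear map of $\ZR^{n+1}$, of distortion $\rho^{o(1)}$, which sends $(\vt^{(i)},1)$ to the $i$-th basis vector for $i\leq j$. One of the last $n+1-j$ coordinates of the image of $(\vt,1)$ has size at least $\rho^{-o(1)}$. We pigeonhole this coordinate and take it as the new time.

Slopes are also distorted by at most $\rho^{o(1)}$. Given a line through $Z$, the labels $[t]_s$ and $[Z]_s$ are equivalent. So after a harmless rescaling, \eqref{eq-hyp} and $p$ are unchanged in the new coordinates $X=(X^1,\dots,X^n)$. In addition,
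\begin{equation}\label{eq-axes}
\HH\big([X^i]_s\mid t,(X^{i'})_{i'\neq i}\big)=\sigma s\qquad(i\leq j).
\end{equation}

\emph{Step 2: splitting the slopes.} For $u\in[0,1]^n$ let
$$
F(u)=\HH([\vt^1]_{u_1},\dots,[\vt^n]_{u_n}).
$$
This function is nondecreasing and $1$-Lipschitz in each variable, with $F(0)=0$ and $F(s,\dots,s)\geq\beta s$. Let $\e>0$. Integrating along lines parallel and close to the diagonal, we find a point of differentiability $u\in(0,\e)^n$ where the numbers $\beta_i=\partial_iF(u)\in[0,1]$ satisfy $\sum\beta_i\geq\beta-\e$.

Let $\vt_0=([\vt^i]_{u_i})_i$, and put
$$
\vt_*^i=\rho^{u_i}(\vt^i-\vt_0^i),\qquad X_*^i=\rho^{u_i}(X^i-t\vt_0^i),\qquad Y_*=X_*-t\vt_* .
$$
For small $\zeta>0$, the chain rule gives $p\geq\sum_{s}\sum_ip_{s,i}$. Here $s$ runs over the multiples of $\zeta$ in $[0,1-\e-\zeta]$, and
$$
p_{s,i}=\HH\big([Y_*^i]_{s+\zeta}\mid\vt,[Y_*]_s,[Y_*^{<i}]_{s+\zeta}\big).
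$$

\emph{Step 3: one coordinate on one block.} If $i\leq j$, we condition further on $t$ and $(X^{i'})_{i'\neq i}$. Then \eqref{eq-ind} and \eqref{eq-axes} give $p_{s,i}\geq\sigma\zeta$.

Now let $i$ be any index with $\beta_i>0$. Put
$$
\tilde X=\rho^s(X_*-[X_*]_s),\qquad\tilde t=\rho^s(t-[t]_s),\qquad\tilde Y=\tilde X-\tilde t\vt_*,
$$
and
$$
C=\big(\vt_0,\ [\vt_*^{<i}]_\zeta,\ [X_*]_s,\ [t]_s,\ [\tilde Y^{<i}]_\zeta\big).
$$
By monotonicity and \eqref{eq-ind},
$$
p_{s,i}\geq\HH([\tilde Y^i]_\zeta\mid\vt,C)=\HH([\tilde Y^i]_\zeta\mid[\vt_*^i]_\zeta,C).
$$

Fix $C$, and consider the planar system with point $(\tilde X^i,\tilde t)$, slope $\vt_*^i$ and parameter $\rho^\zeta$. By \eqref{eq-ind}, the point and the slope have zero mutual information. For $0\leq s'\leq\zeta$, \eqref{eq-ind} and the differentiability of $F$ give
$$
\HH([\vt_*^i]_{s'}\mid C)=\HH([\vt_*^i]_{s'}\mid\vt_0,[\vt_*^{<i}]_\zeta)=\beta_is'+o(\zeta),
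$$
uniformly in $s$. Since $(\vt,Y,[t]_s)$ determines $C$ and the planar line, we also have
$$
\HH\big([\tilde t]_{s'}\mid C,[\vt_*^i]_\zeta,[\tilde Y^i]_\zeta\big)\geq\HH([t]_{s+s'}\mid\vt,Y,[t]_s)=\sigma s' .
$$
So Lemma \ref{lem-planar} gives $p_{s,i}\geq\zeta\min\{1,\sigma+\beta_i\}-o(\zeta)$.

\smallskip
Summing and letting $\zeta\to0$, we obtain
$$
p\geq(1-\e)\sum_{i\,:\ i\leq j\text{ or }\beta_i>0}\min\{1,\sigma+\beta_i\}.
$$
The sum is at least $\sum\beta_i$, and also at least $j\sigma+\min\{1-\sigma,\sum\beta_i\}$. If $\beta-\e>n-\sigma$, then every $\beta_i$ exceeds $1-\sigma$ and the sum equals $n$. Letting $\e\to0$ proves all three assertions. \qed

\section{Proof of Proposition \ref{prop-main}}\label{sec-pf}

\subsection{Wave packets}
Fix a large integer $J$ and put $\delta=\frac1{2J}$. We keep $J$ fixed while $R\to\infty$, until the end of Subsection \ref{sec-chain}. After enlarging $R$ by a bounded factor, $K=R^\delta$ is a power of $2$. By splitting $f$ and $X$ and using symmetries, we may assume that ${\rm supp}\,\widehat f\subset[0,1]^n$ and $X\subset\ZR^n\times[0,R)$.

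Let $0\leq i\leq J$ and $r=K^i$. A \emph{packet of level $i$} is a triple $V=(\tau_V,I_V,y_V)$. Here $\tau_V\subset[0,1]^n$ is a dyadic $r^{-1}$-cube with center $\xi_V$, the interval $I_V=[t_V,t_V+r^2)\subset[0,R)$ is dyadic, and $y_V\in r\ZZ^n$. The \emph{axis} of $V$ is the line $x+2(t-t_V)\xi_V=y_V$. We identify a packet of level $0$ with the point $(y_V,t_V)$.

Fix $\psi\in C_c^\infty((-\pi,\pi)^n)$ equal to $1$ on $[-1,1]^n$, and define
$$
\widehat{\phi_V}(\xi)=r^{n/2}\psi(r(\xi-\xi_V))e^{-iy_V\cdot\xi-it_V|\xi|^2}.
$$
For $t\in I_V$, the function $\eit\phi_V$ is $O(r^{-n/2})$ and decays rapidly at scale $r$ away from the axis. Packets of one level with a common time interval satisfy
\begin{equation}\label{eq-bessel}
\Big\|\sum a_V\phi_V\Big\|_2^2\lesssim\sum|a_V|^2 .
\end{equation}
Fix $\tau_V$ and $I_V$, and suppose that $\widehat F$ is supported in $\xi_V+[-\frac1r,\frac1r]^n$. Expansion in a Fourier series gives
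\begin{equation}\label{eq-sample}
F=\sum_{y_V}a_V\phi_V,\qquad a_V=r^{n/2}e^{it_V\Delta}F(y_V),\qquad\sum_{y_V}|a_V|^2=\|F\|_2^2 .
\end{equation}

Let $V$ have level $i$ and $T$ have level $i+1$. Put $\mathcal A_i(V,T)=r^{n/2}e^{it_V\Delta}\phi_T(y_V)$ if $\tau_T\subset\tau_V$ and $I_V\subset I_T$, and put $\mathcal A_i(V,T)=0$ otherwise. We expand $f$ at level $J$ and iterate \eqref{eq-sample}. This shows that the values of $\eit f$ on $X$ are entries of $\mathcal A_0\cdots\mathcal A_{J-1}\mathbf a$ for a vector $\mathbf a$ with $\|\mathbf a\|_{\ell^2}=1$.

We attach two more labels to these packets:
\begin{itemize}
\item $D(V)$ consists of $\tau_V$, $I_V$ and the lattice $Kr$-cube containing $y_V$;
\item $Q(T)$ consists of the dyadic $r^{-1}$-cube containing $\tau_T$, the interval $I_T$, and the lattice $K^2r$-cube containing $y_T$.
\end{itemize}
We call $V$ a \emph{predecessor} of $T$, and $T$ a \emph{successor} of $V$, if $\tau_T\subset\tau_V$, $I_V\subset I_T$, and at time $t_V$ the axis of $T$ is within $R^\epsilon Kr$ of the spatial cube in $D(V)$. This relation depends on $V$ only through $D(V)$.

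We let $\epsilon\to0$ so slowly that, by Schur's test, the remaining entries form a matrix of norm $O(R^{-100n})$. We delete these entries. The error is negligible here and below, since $\|\mathcal A_i\|\lesssim K$ by \eqref{eq-bessel} and \eqref{eq-sample}. Only $R^{O(1)}$ packets are now linked to $X$, and we discard the others.

The next theorem is the refined decoupling inequality \cite[Theorem 4.2]{GIOW}, which rests on \cite{BD}, applied on slices parallel to a plane. The form below, with planes, tails and unit suprema, is contained in the weighted decoupling proposition of \cite[Section 2.3]{OAI}.

\begin{theorem}\label{thm-dec}
Let $1\leq j\leq n$, $p=\frac{2(j+2)}j$ and $\e>0$. Consider packets $T$ of width $K$ with a common time interval $I$, whose frequencies $\xi_T$ lie within $O(1/K)$ of a $j$-dimensional affine plane. Let $Y\subset\ZR^n\times I$ be $1$-separated, and suppose that each point of $Y$ is within $K^{1+\e}$ of at most $\mu$ of the axes, where $\mu\geq1$. Then
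$$
\sum_{(x,t)\in Y}\Big|\sum_Ta_T\eit\phi_T(x)\Big|^p\leq C_\e K^\e\mu^{\frac p2-1}K^{n+2-\frac{np}2}\sum_T|a_T|^p .
$$
\end{theorem}

By a \emph{$j$-slab} we mean the $(n+1)K^{-i-1}$-neighborhood of a $j$-dimensional affine plane in frequency space.

\begin{lemma}\label{lem-step}
Let $\ZV$ and $\ZT$ be families of packets of levels $i$ and $i+1$, and let $\mathcal N$ be the squared norm of the corresponding submatrix of $\mathcal A_i$. Suppose that each $T\in\ZT$ has at most $\eta$ predecessors in $\ZV$.
\begin{enumerate}
\item[(a)] If these predecessors use at most $\ell$ time intervals, then $\mathcal N\lesssim\ell$.
\item[(b)] If each $V\in\ZV$ has at most $\mu$ successors in $\ZT$, then $\mathcal N\lesssim\mu\eta K^{-n}$.
\item[(c)] Suppose that, for each $Q$, the frequencies of the packets $T\in\ZT$ with $Q(T)=Q$ are covered by $W$ $j$-slabs. Then $\mathcal N\lessapprox WK^2(\eta K^{-n-2})^{\frac2{j+2}}$.
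\end{enumerate}
\end{lemma}

\begin{proof}
For (a), fix $\tau_V$ and $I_V$. Apply \eqref{eq-sample} and \eqref{eq-bessel} to the packets $T$ that have a predecessor with these data, and then sum. Part (b) is Schur's test.

For (c), note that the successors of a given $V$ involve only $R^{o(1)}$ values of $Q$. By Cauchy--Schwarz it suffices to treat one $Q$ and one slab. By parabolic rescaling we may take $r=1$. By dyadic pigeonholing we may assume that there are $M$ packets $T$, all with $|a_T|\sim1$, and that each $V$ has $\sim\mu$ successors among them. Then $\#\ZV\lesssim M\eta/\mu$. H\"older's inequality and Theorem \ref{thm-dec} give
$$
\sum_V\Big|\sum_T\mathcal A_i(V,T)a_T\Big|^2\lessapprox\Big(\frac{M\eta}\mu\Big)^{1-\frac2p}\mu^{1-\frac2p}K^{\frac{2(n+2)}p-n}M^{\frac2p}=MK^2(\eta K^{-n-2})^{\frac2{j+2}} .\qedhere
$$
\end{proof}

\subsection{A random chain of packets}\label{sec-chain}
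Consider a sequence $\mathbf T=(\ZT_0,\dots,\ZT_J)$ of families of levels $0,\dots,J$. Within $\mathbf T$ we record the following counts:
\begin{itemize}
\item for $V\in\ZT_i$ with $i<J$, the number $\mu(V)$ of its successors, and the number $\omega(V)$ of packets $V'$ with $D(V')=D(V)$;
\item for $T\in\ZT_{i+1}$, the number $\eta(T)$ of its predecessors, and the number $q(T)$ of packets $T'$ with $Q(T')=Q(T)$.
\end{itemize}
For each $Q$ and each $1\leq j\leq n-1$, we also partition the packets $T$ with $Q(T)=Q$ greedily. At each step we remove a largest group whose frequencies lie in one $j$-slab. Let $d_j(T)$ be the size of the group containing $T$.

To \emph{refine} $\mathbf T$, we split each $\ZT_i$ according to the dyadic sizes of all these counts. We keep the sequence of classes for which the restricted product of the $\mathcal A_i$ has the largest norm. The norm drops by at most $(\log R)^{O_J(1)}$. In particular it stays positive, so no retained count is zero.

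Start with $\ZT_0=X$ and all packets linked to it, and refine $\lfloor\log\log R\rfloor$ times. The numbers $\#\ZT_i$ and the selected sizes of $\mu,\omega,\eta,q$ never increase, and they lie in $[1,R^{O(1)}]$. So there are consecutive stages $\mathbf T^0\supset\dots\supset\mathbf T^{J+1}$ along which they change only by factors $R^{o(1)}$. That is, $\#\ZT^s_i\approx M_i$ for all $s$, and for $s\leq J$ the counts taken in $\mathbf T^s$ satisfy
$$
\mu(V)\approx\mu_i,\quad\omega(V)\approx\omega_i,\quad\eta(T)\approx\eta_i,\quad q(T)\approx q_i\qquad(V\in\ZT_i^{s+1},\ T\in\ZT_{i+1}^{s+1}).
$$
Counting the links in $\mathbf T^1$ in two ways gives $M_i\mu_i\approx M_{i+1}\eta_i$.

Let $d_{i,j}$ be the size on $\ZT^1_{i+1}$ of $d_j$, taken in $\mathbf T^0$. For each $Q$, the corresponding packets of $\ZT^1_{i+1}$ are covered by $\lessapprox q_i/d_{i,j}$ $j$-slabs. By the greedy choice, no $j$-slab contains more than $O(d_{i,j})$ of them. Also, the predecessors in $\mathbf T^1$ of a packet in $\ZT_{i+1}^1$ take $\lessapprox\eta_i/\omega_i$ values of $D$. So Lemma \ref{lem-step}, applied to $\mathbf T^1$, gives
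\begin{equation}\label{eq-product}
\sum_{X}|\eit f|^2\lessapprox\prod_{i<J}\mathcal N_i,
\end{equation}
where
\begin{equation}\label{eq-Ni}
\mathcal N_i=\min\Big\{K^2,\ \frac{\eta_i}{\omega_i},\ \frac{\mu_i\eta_i}{K^n},\ \min_{1\leq j<n}\frac{q_i}{d_{i,j}}K^2\Big(\frac{\eta_i}{K^{n+2}}\Big)^{\frac2{j+2}}\Big\}.
\end{equation}

Now choose $V_J$ uniformly in $\ZT_J^{J+1}$. For $i=J-1,\dots,0$, choose $V_i$ uniformly among the $\approx\eta_i$ predecessors of $V_{i+1}$ in $\ZT_i^{i+1}$. Each chain has probability $\approx(M_J\prod\eta_i)^{-1}$. By downward induction, each value of $V_i$ has probability $\lessapprox1/M_i$. Write $z=(x,t)=V_0\in X$ and $\xi=\xi_{V_J}$.

Let $\tau_u$ be the dyadic cube of side $\sim R^{-u}$ containing $\xi$, and let $\xi_u$ be its center. Let $I_l$ be the dyadic interval of length $\sim R^l$ containing $t$. For $0\leq w\leq l\leq\min\{2w,1\}$, the \emph{tube of width $R^w$ and length $R^l$} is the label
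$$
T^{w,l}=\big(\tau_{l-w},\ I_l,\ \text{the lattice $R^w$-cube containing }x+2t\xi_{l-w}\big).
$$
We use the language of Subsection \ref{sec-labels} with $\rho=R$. The following facts are immediate from the definition:
\begin{itemize}
\item $T^{w',l'}$ determines $T^{w,l}$ if $l'\leq l$ and $l'-w'\geq l-w$;
\item for $w\leq l'\leq l$, the pairs $(T^{w,l},I_{l'})$ and $(T^{w,l'},\tau_{l-w})$ are equivalent.
\end{itemize}
By induction on $i$, the point $z$ is within $R^{o(1)}K^i$ of the axis of $V_i$. Hence $V_i$ is equivalent to $T^{i\delta,2i\delta}$, and $(V_0,\dots,V_i)$ is equivalent to $(z,\tau_{i\delta})$.

We condition on an event of probability $R^{-o(1)}$ so that all tuples of these labels with parameters in $\delta\ZZ$ are flat. The upper bounds on probabilities above persist. In the following identities we omit errors $o(1)$.

We have $\HH(V_i)=\log_RM_i$ and $\HH(V_i\mid V_{i+1})\leq\log_R\eta_i$. The dimension of the whole chain then forces $\HH(V_i\mid V_{i+1},\dots,V_J)=\log_R\eta_i$. Moreover, $V_{i+1}$ and $I_{V_i}$ leave $\lessapprox\omega_i$ choices for $V_i$. The chain rule now gives
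\begin{equation}\label{eq-chain}
\begin{gathered}
\HH(z\mid V_i)=\sum_{s<i}\log_R\eta_s,\qquad\HH(\tau_{i\delta}\mid z)=\sum_{s<i}\log_R\mu_s,\\
\HH(I_{V_{i'}}\mid V_i)\geq\sum_{i'\leq s<i}\log_R\frac{\eta_s}{\omega_s}\qquad(i'<i).
\end{gathered}
\end{equation}
The label $Q(V_{i+1})$ takes $\lessapprox M_{i+1}/q_i$ values. So for any $j$-dimensional plane $\Pi$ determined by $Q(V_{i+1})$,
\begin{equation}\label{eq-nonconc}
\mathbb P\big({\rm dist}(\xi,\Pi)\leq K^{-i-1}\big)\lessapprox d_{i,j}/q_i .
\end{equation}

We now let $J\to\infty$. For each $J$ we take $R$ from our sequence so large that $K\geq J$ and all the exponents $o(1)$ above are at most $\delta^2$. Along a subsequence, all tuples of the labels $z,\tau_u,I_l,T^{w,l}$ are flat, with dimensions that are Lipschitz in the parameters. Since $K^{-n}\lessapprox\mathcal N_i\leq K^2$, we may also assume that $\sum_{2i\delta<l}\log_R\mathcal N_i$ converges uniformly to a Lipschitz function $\varphi(l)$ with $\varphi'\leq1$. Define
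$$
c(u)=1-\varphi'(2u),\qquad P(u)=\HH(z\mid T^{u,2u}),\qquad A(u)=\HH(\tau_u\mid z),
$$
and $g_0=n+2-2c-P'$. Then (P1) follows from \eqref{eq-product}. From \eqref{eq-Ni} and \eqref{eq-chain} we get
\begin{equation}\label{eq-limit}
g_0\leq A'\leq n,\qquad\HH(I_{l'}\mid T^{w,l})\geq\varphi(l)-\varphi(l')\quad(l'\leq l).
\end{equation}

The last term in \eqref{eq-Ni} shows that the sum of $\log_R(q_i/d_{i,j})$, over the steps $[i\delta,(i+1)\delta]$ inside a given interval, has lower limit at least $\frac2{j+2}\int(g_0-jc)$ over that interval. This has the following consequence.

\smallskip
\noindent($\ast$) \emph{If $\int_v^{v'}(g_0-jc)>0$, then we can choose steps $[i\delta,(i+1)\delta]\subset[v,v']$ for which the probability in \eqref{eq-nonconc} tends to $0$.}

\subsection{Comparing tubes}

\begin{intu}
Proposition \ref{prop-proj} will tell us how quickly the number of points of $X$ in a tube grows with its width. We would like growth at width $R^w$, detected at any length, to persist for all longer tubes. The function $\Lambda$ below is a version of this count for which that is true.
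\end{intu}

For $w\leq l'\leq l$, put $S_w(l',l)=\HH(I_{l'}\mid T^{w,l})\in[0,l-l']$. This quantity is continuous and nondecreasing in $w$. It is also subadditive:
$$
S_w(l'',l)\leq S_w(l'',l')+S_w(l',l).
$$
So its sums over partitions of $[l',l]$ converge to their supremum as the mesh tends to $0$. The limit is additive and Lipschitz, and we write it as
$$
S^*_w(l',l)=\int_{l'}^l\sigma(w,\cdot).
$$
It is still nondecreasing in $w$. We have $0\leq\sigma\leq1$, and $\sigma(w,l)\geq\varphi'(l)$ by \eqref{eq-limit}. Define
$$
\Phi(w,l)=\HH(z\mid T^{w,l}),\qquad\Lambda(w,l)=\Phi(w,w)+S_w^*(w,l).
$$

\begin{lemma}\label{lem-mono}
The function $(\Lambda-\Phi)(w,w+u)$ is nondecreasing in both $w$ and $u$.
\end{lemma}

\begin{proof}
For $u'<u$, the chain rule gives
$$
\Phi(w,w+u')+S_w(w+u',w+u)-\Phi(w,w+u)=\HH(\tau_u\mid T^{w,w+u'})-\HH(\tau_u\mid z,\tau_{u'}).
$$
The right side is nonnegative and nondecreasing in $w$. We sum this identity over a partition of $[0,u]$ and let the mesh tend to $0$.
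\end{proof}

Put $l_w=\min\{2w,1\}$ and $\Omega(w)=\Lambda(w,l_w)$ for $0\leq w\leq1$. Then $\Omega(0)=0$ and $\Omega(w)+w$ is nondecreasing. So $\Omega'$ exists almost everywhere and is integrable, and the increments of $\Omega$ dominate the integrals of $\Omega'$. For $0\leq u\leq\hf$, define
$$
g(u)=n+2-2c(u)-\Omega'(u),\qquad k(u)=u-S^*_{1-u}(1-u,1).
$$
The function $k$ is nondecreasing. By Lemma \ref{lem-mono}, $\Omega'\geq P'$ on $[0,\hf]$. Thus $g\leq g_0\leq A'\leq n$.

The hypotheses on $X$ give $\Phi(w,w)\leq\al w+\bg$ and $\Phi(\hf,\hf)\leq\bl$. Hence, for $u\leq\hf$,
\begin{equation}\label{eq-Omega}
\begin{gathered}
(n+2)u-G(u)\leq\Omega(u)\leq(\al+1)u+\bg,\qquad\Omega(\hf)\leq\bl+\hf-k(\hf),\\
\Omega(1-u)\leq\al(1-u)+\bg+u-k(u).
\end{gathered}
\end{equation}
The first line gives (P2).

Let $p(w)=n-g(w)$ for $w<\hf$, and $p(w)=\Omega'(w)$ for $w>\hf$. In both cases $p$ is the derivative of $\Omega(w)-\varphi(l_w)$.

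\begin{lemma}\label{lem-local}
For almost every $(w,l)$ with $w<l<l_w$, the following holds with $v=l-w$ and $\sigma=\sigma(w,l)$. We have $p(w)\geq0$. If $\sigma>0$, then:
\begin{enumerate}
\item[(a)] $p(w)\geq g(v)$;
\item[(b)] if $g(v)>n-\sigma$, then $p(w)\geq n$;
\item[(c)] if $v\in B_j$, then $p(w)\geq j\sigma+\min\{1-\sigma,g(v)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta>0$ be small. Inside $T=T^{w,l}$, consider the smaller box $T'=T^{w-\zeta,l-\zeta}$ and the thinner tube $T''=T^{w-\zeta,l}$. Lemma \ref{lem-mono} gives
$$
\Lambda(w,l)-\Lambda(w-\zeta,l-\zeta)\geq\Phi(w,l)-\Phi(w-\zeta,l-\zeta)=\HH(T'\mid T).
$$
Since $S^*_w$ is nondecreasing in $w$ and $\sigma\geq\varphi'$, it follows that
$$
\Omega(w)-\Omega(w-\zeta)\geq\HH(T'\mid T)-S^*_w(l-\zeta,l)+\varphi(l_w)-\varphi(l_{w-\zeta}).
$$
So almost everywhere
\begin{equation}\label{eq-p}
p(w)\geq\limsup_{\zeta\to0}\zeta^{-1}\HH(T'\mid T)-\sigma .
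\end{equation}

Next we show that, locally in $L^1(dw\,dl)$ as $\zeta\to0$,
\begin{equation}\label{eq-L1}
\zeta^{-1}\HH(I_{l-\zeta}\mid T'')\to\sigma,\qquad\zeta^{-1}\big(\HH(\tau_{v+\zeta}\mid T)-\HH(\tau_{v+\zeta}\mid T')\big)\to0 .
\end{equation}
For the first limit, the integral in $l$ of $\zeta^{-1}(S_w^*-S_w)(l-\zeta,l)\geq0$ is an average of errors of partitions of mesh $\zeta$. It therefore tends to $0$. Replacing $w$ by $w-\zeta$ is harmless, by continuity of translation in $L^1$. For the second limit, fix $v$. The function $l\mapsto\HH(\tau_{v+\zeta}\mid T^{l-v,l})$ is nondecreasing with values in $[0,n\zeta]$. So the integral in $l$ is at most $n\zeta$.

We pass to a sequence $\zeta\to0$ along which \eqref{eq-L1} holds almost everywhere. Fix such a point $(w,l)$. We may also assume that $l$ is a Lebesgue point of $\sigma(w,\cdot)$, and that $v$ is a Lebesgue point of $A'$, $g_0$ and $c$. Since $\HH(T'\mid T)\geq\HH(I_{l-\zeta}\mid T'')$, we already have $p(w)\geq0$.

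By \eqref{eq-L1}, subadditivity and $S_{w-\zeta}\leq S^*_w$, for $0\leq s\leq1$ we have
$$
\HH(I_{l-s\zeta}\mid T'')=\sigma s\zeta+o(\zeta).
$$
Since $(z,\tau_v)$ determines $T$, we also have
$$
\HH(\tau_{v+s\zeta}\mid T)\geq A(v+s\zeta)-A(v)=A'(v)s\zeta+o(\zeta).
$$

Fix $T$ and rescale it to unit size. That is, up to a translation put
$$
Z=\big(R^{-w}(x+2t\xi_v),\,R^{-l}t\big),\qquad\vt=-2R^v(\xi-\xi_v),\qquad\rho=R^\zeta,
$$
and round $Z$ and $\vt$ at scale $\rho^{-1}$. Then $Z$ is equivalent to $T'$, and $(\vt,Y)$ is equivalent to $T''$. Let $\zeta\to0$, taking $R$ large enough for each $\zeta$. We obtain a system that satisfies \eqref{eq-hyp} with $\beta=A'(v)\geq g(v)$. By \eqref{eq-p}, $p(w)\geq\HH(Z)-\sigma$. So (a) and (b) follow from Proposition \ref{prop-proj}.

Suppose that $v\in B_j$. Then $g_0(v)>(j-1)c(v)$. So for small $\zeta$, ($\ast$) applies on $[v,v+\zeta^2]$ to planes of dimension $j-1$. For the steps $i$ that it provides, $Q(V_{i+1})$ determines $\tau_v$. It also determines $t$ and $x+2t\xi_v$ to within $R^{2v+O(\zeta^2)}$ and $R^{v+O(\zeta^2)}$ respectively. Since $w>v$, it determines $T'$. Hence, for typical values of $T$, the slope $\vt$ is $j$-broad with $\Delta=R^{-\zeta^2}=\rho^{-\zeta}$. Now (c) follows from Proposition \ref{prop-proj}(c).
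\end{proof}

\subsection{Conclusion of the proof}

\emph{(P3).} Let $v<w<\hf$, with midpoint $y$. Then $\sigma(w,w+v)\geq\varphi'(2y)=1-c(y)$. We apply Lemma \ref{lem-local}(a) and (c), noting that the bound in (c) is increasing in $\sigma$.

\smallskip
\emph{(P4).} Let $w$ be a Lebesgue point of $c$ and $g$ at which (P3) holds for almost every $v$. Suppose that $w\in B_n$ and $c(w)<1$. Let $v\uparrow w$ in such a way that $g(v)\to g(w)$, and both $c(v)$ and $c(\frac{v+w}2)$ tend to $c(w)$. Then (P3) gives
$$
n-g(w)\geq n(1-c(w))+c(w),
$$
which contradicts $w\in B_n$.

\smallskip
\emph{(P5).} Let $u<u'<\hf$ and $w=1-u'$. The inequality $k(u')<E(u')$ means that
$$
\int_0^{u'}\big(1-\sigma(w,w+v)\big)\,dv<\int_0^{u'}e(v)\,dv .
$$
So by (P4), for a set of $v$ of positive measure,
$$
1-\sigma(w,w+v)<e(v)\leq g(v)-(n-1)\leq1 .
$$
By Lemma \ref{lem-local}(b), $\Omega'\geq n$ almost everywhere on $(\hf,1-u)$. Hence $\Omega(1-u)\geq\Omega(\hf)+n(\hf-u)$. Together with \eqref{eq-Omega}, this gives (P5).

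\smallskip
\emph{(P6).} For almost every $v\in B_n$ and almost every $w\in(\hf,1-v)$, Lemma \ref{lem-local} gives $\Omega'(w)\geq n\sigma(w,w+v)\geq n\sigma(\hf,w+v)$. Integrating in $w$,
$$
\Omega(1-v)\geq\Omega(\hf)+n(\hf-v)-nk(\hf).
$$
We combine this with \eqref{eq-Omega} and let $v\to\einf B_n$. This completes the proof of Proposition \ref{prop-main}. \qed

\subsection{Remark}
Proposition \ref{prop-main} holds for all $n\geq2$. The restriction $n\geq6$ enters only through the one-variable Lemma \ref{lem-key}. We do not know whether \eqref{eq-main} holds for $2\leq n\leq5$. We also make no claim of optimality when $\la<R^{n/4}$, or when $\gamma$ is a positive power of $R$.

\end{document}
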